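\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\loc}{\mathrm{loc}}

\title{Multiplier rigidity for automorphisms of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an infinitesimal form of McMullen's multiplier rigidity theorem for all automorphisms of positive entropy of complex projective surfaces, including K3 and rational surfaces. Unless the automorphism is a Kummer example, every deformation along which the unstable multipliers are stationary is birationally trivial to first order. It follows that a stable algebraic family is generically either birationally trivial or a family of Kummer examples. The result also identifies the kernel of the complex multiplier covariance form of Bianchi--He in this setting.

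The main tool is an algebraization theorem for invariant structures which are holomorphic only along stable and unstable manifolds.
\end{abstract}

\maketitle

\section{Introduction}

In Sullivan's dictionary, multipliers of periodic orbits correspond to lengths of closed geodesics. The basic rigidity result about them is due to McMullen \cite{McM87}: a stable algebraic family of rational maps is trivial or consists of flexible Latt\`es maps, and outside these families the multipliers determine a map up to finitely many choices. Ji--Xie \cite{JX23} gave a new proof based on homoclinic orbits. In higher dimension, Gauthier--Taflin--Vigny \cite{GTV23} obtained a generic finiteness theorem for endomorphisms of $\PP^k$, and Cantat--Dujardin \cite{CD26} proved the analogue of McMullen's theorem for complex H\'enon maps. Bianchi--He \cite{BH26} applied the latter result to the path metric of a covariance form on hyperbolic components. The kernel of their form consists of the directions in which all unstable multipliers are stationary. The question behind this thermodynamic geometry is therefore whether the unstable multipliers detect every \emph{infinitesimal} deformation.

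In this paper, we answer this question for the other main class of invertible holomorphic systems in dimension two, the automorphisms of projective surfaces. The extension of McMullen's theorem to automorphisms of K3 surfaces is raised in \cite[\S5.4.4]{Xie25}, and to our knowledge it was open even for families. The method of \cite{CD26} rests on escape rates and on the divergence of the Lyapunov exponent, and does not apply to compact surfaces. Moreover, there are now true exceptions. An automorphism is a \emph{Kummer example} if, after contracting periodic curves, it is induced by an affine automorphism of a complex torus on a quotient of the torus by a finite group. A hyperbolic matrix in $\mathrm{SL}_2(\mathbb Z)$, acting on the square of a varying elliptic curve, gives a non-trivial family with constant multipliers.

A \emph{holomorphic family} $(X_t,f_t)_{t\in\Lambda}$ is a proper submersion $\cX\to\Lambda$ whose fibers $X_t$ are connected surfaces, with an automorphism $F$ of $\cX$ inducing $f_t$ on $X_t$. For a family over the unit disc $\D$, write $(X,f)=(X_0,f_0)$ and $E:=T\cX|_X$. The differential $DF$ acts on the exact sequence
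$$
0\to TX\to E\to\mathcal O_X\,\partial_t\to0 .
$$
We say that the family is \emph{birationally trivial to first order} if $\partial_t$ lifts to a $DF$-invariant meromorphic section of $E$. The poles of such a section are periodic curves. If $f$ has no periodic curve, the condition says that the first order deformation of the pair $(X,f)$ is trivial. We write $\lambda^u(z)$ for the unstable multiplier of a saddle periodic point $z$, and $z_t$ for the continuation of $z$.

\begin{thm}\label{t:main}
Let $(X_t,f_t)_{t\in\D}$ be a holomorphic family. Assume that $X$ is projective, and that $f$ has positive entropy and is not a Kummer example. The following are equivalent.
\begin{enumerate}
\item $\frac{d}{dt}\big|_{t=0}\lambda^u(z_t)=0$ for every saddle periodic point $z$ of $f$ outside the periodic curves.
\item The family is birationally trivial to first order.
\end{enumerate}
\end{thm}

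No hyperbolicity, genericity or non-resonance is assumed, and $f$ need not preserve an area form. The first consequence is the counterpart of McMullen's theorem. We call a family \emph{stable} if every saddle periodic point can be followed as a saddle along every path in $\Lambda$.

\begin{cor}\label{c:families}
Let $\cX\subset\Lambda\times\PP^N$ be a holomorphic family of automorphisms of positive entropy over a connected Riemann surface. Assume that the unstable multipliers of all saddle points are locally constant, or that the family is algebraic and stable. Then either all but countably many $f_t$ are Kummer examples, or the $f_t$ are pairwise birationally conjugate for $t$ outside a discrete set.
\end{cor}

The second consequence concerns the complex multiplier covariance form $\langle\cdot,\cdot\rangle_{\rm cmc}$ of \cite{BH26}. Its definition only requires a mixing, locally maximal hyperbolic set.

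\begin{cor}\label{c:metric}
Let $(X_t,f_t)_{t\in\Lambda}$ be a holomorphic family over a complex manifold, with $(X_0,f_0)$ as in Theorem~\ref{t:main}. Some iterate of $f_0$ has a mixing, locally maximal hyperbolic set for which the kernel of $\langle\cdot,\cdot\rangle_{{\rm cmc},0}$ is exactly the space of birationally trivial directions.

In particular, suppose that $f_0$ has no periodic curve and that the Kodaira--Spencer map at $0$ is injective. Then this form is a Hermitian metric near $0$, and the unstable multipliers of $\dim\Lambda$ suitable saddle points are local coordinates at $0$.
\end{cor}

For instance, the last statement applies to every automorphism of positive entropy of a very general K3 surface of tridegree $(2,2,2)$ in $(\PP^1)^3$, and to its $17$-dimensional space of deformations.

\subsection{Strategy of the proof}
We fix a suitable saddle point $p$, whose invariant manifolds $W^u(p)$ and $W^s(p)$ are transcendental entire curves. The core of the paper is Theorem~\ref{t:sandwich}. It considers an invariant subbundle $V$ of an equivariant vector bundle, holomorphic along $W^u(p)$, and an invariant subbundle $V'$, holomorphic along $W^s(p)$. If $V\subset V'$ at the transverse homoclinic points, then there is an \emph{algebraic} invariant subbundle between them.

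When $V$ and $V'$ have the same rank, they define two entire curves in a Grassmannian bundle which meet as often as two curves in a surface. An energy estimate for their limit currents gives a Bernstein--Walsh inequality, and a dimension count then shows that both curves do lie in an algebraic surface. The general case is reduced to this one: if $V$ is not holomorphic in the stable direction, its divided differences blow up, and their limit direction enlarges $V$ inside $V'$.

To apply this, we expand the multipliers of orbits that follow two homoclinic loops. Stationarity of the leading term forces one of a few inclusions $V\subset V'$. The resulting algebraic object is an invariant lift of $\partial_t$, a web, or an affine connection. The last two exist only for Kummer examples.

\subsection{Related work}
Kummer examples were characterized by their measure of maximal entropy by Cantat--Dupont \cite{CDu20} and Filip--Tosatti \cite{FT21}, and by the existence of an invariant foliation by Cantat--Favre \cite{CF03}. Expansions along homoclinic orbits appear in \cite{JX23,CD24} and, together with Birkhoff invariants, in \cite{DKL23}. Our algebraization argument is related to Sadullaev's criterion \cite{Sad82}, to the polynomial method for curves with many incidences \cite{GK15}, and to the use of Ahlfors currents in \cite{DFG23}. The divided differences recall Journ\'e's lemma \cite{Jou88} and the templates of Tsujii--Zhang \cite{TZ23}.

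\subsection{Organization of the paper}
Section~\ref{s:prelim} contains the dynamical background and two criteria for being a Kummer example. The algebraization theorem is proved for equal ranks in Section~\ref{s:alg} and in general in Section~\ref{s:incl}. In Section~\ref{s:homoclinic}, we study multipliers near homoclinic orbits. Theorem~\ref{t:main} and its corollaries are proved in Section~\ref{s:proof}.

\section{Green currents, homoclinic points, and Kummer examples}\label{s:prelim}

Throughout the paper, $f$ is an automorphism of a smooth projective surface $X$, of entropy $\log d>0$. We write $\D_r$ for the disc of radius $r$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Green currents}
We use the following standard facts; see \cite{Can01,Duj06,Can14,CDu20}. The norm of $(f^n)^*$ on $H^{1,1}(X)$ is $O(d^{|n|})$, and $f$ preserves no pencil of curves. There are finitely many periodic curves, and they can be contracted to normal singular points. There are positive closed $(1,1)$-currents $T^\pm$ with continuous potentials, unique up to scale, such that $f^*T^\pm=d^{\pm1}T^\pm$. If $D$ is a holomorphic disc and $\chi\geq0$ is a test function on it, then $d^{-n}f^n_*(\chi[D])$ converges to a multiple of $T^-$. The probability measure $\mu=T^+\wedge T^-$ is mixing and hyperbolic, and gives no mass to curves.

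In a coordinate bidisc $\D^2$, a \emph{horizontal graph} is a curve $y=h(x)$, $x\in\D$, with $|h|,|h'|\le1/20$. Vertical graphs are defined symmetrically. A horizontal and a vertical graph meet at exactly one point, transversally. Pesin theory, the closing lemma \cite{Kat80}, and the product structure of $\mu$ (see \cite{Duj06,CDu20}, following \cite{BLS93}) provide a bidisc and a compact set $P$ in it, with $\mu(P)>0$, having the following properties.
\begin{enumerate}
\item[(P1)] For $z\in P$, the local stable manifold $W^s_\loc(z)$ is a vertical graph.
\item[(P2)] If $n$ is large, $z,f^n(z)\in P$, and $\Delta$ is a horizontal graph, then $f^n(\Delta)$ contains a horizontal graph through $f^n(\Delta\cap W^s_\loc(z))$.
\item[(P3)] $T^+\geq\int[W^s_\loc(z)]\,d\nu^+(z)$ for a non-zero measure $\nu^+\ll\mu|_P$.
\item[(P4)] The symmetric statements hold for $f^{-1}$, and there is a saddle periodic point $p$ whose local unstable and stable manifolds $D^u,D^s$ are a horizontal and a vertical graph.
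\end{enumerate}

\subsection{The base saddle point}
We fix $p$ as in (P4) and replace $f$ by an iterate fixing $p$. This is harmless. An invariant lift of $\partial_t$ for an iterate gives one for $f$ by averaging, and being a Kummer example depends only on $\mu$ \cite{CDu20}.

\begin{lem}\label{l:count}
For all large $n$, the disc $f^n(D^u)$ contains at least $cd^n$ disjoint horizontal graphs, and $f^{-n}(D^s)$ contains at least $cd^n$ disjoint vertical graphs.
\end{lem}

\begin{proof}
By (P3), the measure $T^+\wedge[D^u]$ dominates the image of $\nu^+$ under $z\mapsto D^u\cap W^s_\loc(z)$. By mixing, $\nu^+(f^{-n}(P))\geq c$ for large $n$. Consider the parts over $\D_{1/2}$ of the horizontal graphs contained in $f^n(D^u)$. By (P2), their preimages under $f^n$ have total $T^+$-mass at least $c$. Each of these parts has $T^+$-mass at most $C$, since $T^+$ has bounded potentials, so its preimage has mass at most $Cd^{-n}$. This gives the count. Distinct graphs are disjoint because $f^n(D^u)$ is embedded. The second statement is symmetric.
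\end{proof}

Let $\lambda,\kappa$ be the eigenvalues at $p$, with $|\kappa|<1<|\lambda|$. Parametrize $W^u(p)$ and $W^s(p)$ by $\psi^u,\psi^s\colon\C\to X$, with
$$
f(\psi^u(\zeta))=\psi^u(\lambda\zeta),\qquad f(\psi^s(\eta))=\psi^s(\kappa\eta).
$$
Let $\cH$ be the countable set of transverse homoclinic points of $p$. By Lemma~\ref{l:count}, it is non-empty and both curves are Zariski dense. The set $\cH$ accumulates at $p$ along each curve. The only periodic branches of curves at a saddle point are its two local invariant manifolds. Hence $p$ lies on no periodic curve, and $W^u(p)$ is disjoint from these curves.

\subsection{Invariant subbundles}
An \emph{equivariant bundle} is a holomorphic vector bundle $\cE$ on $X$ with a linear lift of $f$. Examples are $T:=TX$, its jet bundles, the bundle $E$, and
$$
\cS:=\operatorname{End}(T)/\C\cdot\mathrm{Id}.
$$

\begin{defn}
A \emph{$u$-bundle} in $\cE$ is an $f$-invariant holomorphic subbundle of $(\psi^u)^*\cE$, and an \emph{$s$-bundle} is an $f$-invariant holomorphic subbundle of $(\psi^s)^*\cE$. A $u$-bundle, or more generally a meromorphic section along $W^u(p)$ of an algebraic fiber bundle, is \emph{algebraic} if its image lies in an algebraic surface.
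\end{defn}

An invariant germ of subbundle at $p$ extends uniquely to a $u$-bundle by iteration. Since $W^u(p)$ is Zariski dense, $\psi^u$ embeds $\C(X)$ in the field of meromorphic functions on $\C$, and a section is algebraic exactly when its coordinates are algebraic over $\C(X)$. Intersections and images of $u$-bundles are always taken over the field of meromorphic functions. These operations preserve algebraicity.

An invariant algebraic section of an equivariant \emph{affine} bundle yields an invariant rational section on $X$. Indeed, its Zariski closure is invariant and generically finite over $X$, and we can take the barycenter of each general fiber.

\subsection{Two criteria for Kummer examples}
Cantat--Favre \cite{CF03} proved that an automorphism of positive entropy which preserves a singular holomorphic foliation is a Kummer example; see also \cite{CDu20}.

\begin{lem}\label{l:irred}
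If $f$ is not a Kummer example, then $T$, $T^*$, $S^2T$ and $\cS$ contain no non-zero proper algebraic $u$-bundle.
\end{lem}

\begin{proof}
A non-zero proper subspace of a fiber of one of these bundles determines one or two tangent directions. Such a $u$-bundle thus gives an irreducible surface $X'\subset\PP(T)$, dominating $X$ and invariant under an iterate of $f$. This iterate lifts to an automorphism of the minimal resolution of $X'$, whose Green currents are the pull-backs of $T^\pm$. Hence the pull-back of $\mu$, which weights all sheets equally, is ergodic. By the Oseledets theorem, the tautological direction on $X'$ is almost everywhere the unstable direction, or almost everywhere the stable one. So there is only one sheet, and $X'$ defines an invariant foliation.
\end{proof}

The second criterion uses the following result \cite[Theorem E]{LPT16}.

\begin{thm}[Loray--Pereira--Touzet]\label{t:LPT}
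A flat meromorphic $\mathfrak{sl}_2$-connection on a projective manifold satisfies at least one of the following.
\begin{enumerate}
\item On a generically finite cover, it is projectively birationally equivalent to a diagonal or unipotent connection.
\item It is projectively birationally equivalent to the pull-back, by a rational map, of a meromorphic connection on a curve.
\item Its monodromy is Zariski dense, and factors projectively through a rational map to a polydisc Shimura modular orbifold $\Gamma\backslash\D^m$ and one of the tautological embeddings of $\Gamma$ in $\mathrm{PGL}_2(\C)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{l:connection}
If $f$ is not a Kummer example, then the affine bundle of torsion-free connections on $T$ has no invariant algebraic section.
\end{lem}

\begin{proof}
Otherwise $f$ preserves a rational connection $\nabla$ on $T$. Its poles are periodic curves, so they avoid $W^u(p)$. The traceless part of the curvature vanishes, since it would span an invariant line in $\cS$. Thus $\nabla$ induces a flat connection on $\PP(T)$. In a rational frame, this is given by a flat $\mathfrak{sl}_2$-connection.

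We claim that no horizontal section of $\PP(T)$ is algebraic. The horizontal germs at $p$ are parametrized by $\PP(T_pX)$, and the algebraic ones form a $Df_p$-invariant set. Cross-ratios of horizontal sections are constant, so this set is everything or has at most two points. If it is non-empty, it contains an eigendirection. The corresponding section is invariant, contradicting Lemma~\ref{l:irred}. This proves the claim and excludes case (1) of Theorem~\ref{t:LPT}.

In case (2), let $\pi$ be the map to the curve. It is non-constant by the claim. The connection is birationally trivial along the general fibers of $\pi$, hence by invariance along those of $\pi\circ f$. As $f$ preserves no pencil, the latter dominate the curve through $\pi$. So the connection on the curve has algebraic horizontal sections, against the claim.

In case (3), let $\pi$ be the map to $\Gamma\backslash\D^m$. Since $\nabla$ is holomorphic along $\psi^u$, it has trivial monodromy along $\psi^u$. Thus $\pi\circ\psi^u$ lifts to a map into $\D^m$, defined on the complement of a discrete subset of $\C$. By Liouville's theorem this map is constant. By Zariski density, $\pi$ is constant, which is impossible because the monodromy is infinite.
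\end{proof}

\section{Algebraicity of subbundles that agree at homoclinic points}\label{s:alg}

This section is devoted to the following result.

\begin{thm}\label{t:equal}
Let $W$ be a $u$-bundle and $W'$ an $s$-bundle in an equivariant bundle $\cE$. If $W(q)=W'(q)$ for all $q\in\cH$, then $W$ is algebraic.
\end{thm}

Let $Y\to X$ be the Grassmannian bundle of subspaces of $\cE$ of the relevant rank. Embed $Y$ in $\PP^N$ and let $\omega$ be the Fubini--Study form. The map $f$ lifts to an automorphism $\hat f$ of $Y$, and $W,W'$ define equivariant lifts to $Y$ of $W^u(p),W^s(p)$.

\subsection{A grid of discs}

\begin{lem}\label{l:grid}
There are a coordinate bidisc in $X$, compact sets $\cA,\cB$ of holomorphic maps $\D\to Y$, and probability measures $\nu_\cA,\nu_\cB$ on them, such that the following statements and their symmetric versions hold.
\begin{enumerate}
\item Each $a\in\cA$ lifts a graph $y=h_a(x)$ with $|h_a|,|h_a'|\le1/10$, and is a limit of lifts of such graphs contained in $W^u(p)$. All the discs of $\cA\cup\cB$ lie in a bounded subset of one affine chart of $\PP^N$.
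\item The current $\int a_*[\D]\,d\nu_\cA(a)$ is dominated by a positive closed current on $Y$.
\item Let $\cA'\subset\cA$ have measure at least $1/10$, and consider a graph $x=k(y)$ with $|k|,|k'|\le1/10$. The $y$-coordinates of its intersections with the graphs $y=h_a(x)$, $a\in\cA'$, form a set of logarithmic capacity at least $c_0$. The constant $c_0>0$ is independent of $\cA'$ and $k$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $H^{1,1}(Y)$ is spanned by $H^{1,1}(X)$ and the Pl\"ucker class, which is invariant. Choose smooth forms $\omega_i$ representing a basis. Iterating the relations $\hat f^*\omega_i=\sum_j m_{ij}\omega_j+dd^cu_i$, we get
$$
(\hat f^n)^*\omega=\sum_i O(d^n)\,\omega_i+dd^cv_n,\qquad\|v_n\|_\infty=O(d^n).
$$
Hence the $n$-th image of a compact piece of a holomorphic curve has area $O(d^n)$. Let $\hat W$ be the lift of $W^u(p)$, and let $\chi\ge0$ be a test function on it, equal to $1$ over $D^u$. The currents $S_n=d^{-n}\hat f^n_*(\chi[\hat W])$ have bounded mass. By the Cauchy--Schwarz inequality, $dS_n$ has mass $O(d^{-n/2})$. Along a subsequence, $S_n$ converges to a positive closed current $S$, whose projection to $X$ is a multiple of $T^-$.

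By the area bound, at least half of the graphs of Lemma~\ref{l:count} have a lift of area at most $C$. To each of these, associate the pair $(h,\sigma)$ formed by its defining function and the area measure of its lift, viewed on $\overline\D$. These pairs lie in a compact metrizable space. After extraction, the uniform probability measures on them converge to a measure $\nu$. The plurisubharmonic function
\begin{equation}\label{e:potential}
\Phi(x,y)=\int\log|y-h(x)|\,d\nu
\end{equation}
satisfies $dd^c\Phi\le CT^-$, and is therefore locally bounded. In particular, the intersection of a fixed vertical graph with a $\nu$-random horizontal graph has a non-atomic law. We make the same construction with vertical graphs.

By Fubini's theorem, there are a horizontal pair and a vertical pair in the two supports whose intersection point is an atom of neither area measure. Take a small bidisc centered at this point, and keep only the graphs whose pairs are close to the two chosen ones. They form a definite proportion of all the graphs, and their lifts have arbitrarily small area over the bidisc. A holomorphic disc of small area has small diameter on its half. So, after halving and rescaling the bidisc, the lifts form normal families of small diameter, and the graphs satisfy the bounds in (1). Every horizontal lift meets every vertical lift, because $W=W'$ on $\cH$. Thus they all lie in one small ball of $\PP^N$.

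Let $\nu_\cA$ be a limit of the uniform probability measures on the remaining horizontal lifts, and let $\cA$ be its support. Then (1) holds, and (2) holds with a multiple of $S$. The function \eqref{e:potential} associated to $\nu_\cA$ is again locally bounded. If $y_a$ denotes the intersection coordinate in (3), we have $|y-h_a(k(y))|\le2|y-y_a|$. Hence $\int\log|y-y_a|\,d\nu_\cA(a)\geq-C$ for $|y|\le1/10$, uniformly in $k$. This gives (3).
\end{proof}

By (1), any $a\in\cA$ and $b\in\cB$ meet above the intersection of their projections. We denote this point of $Y$ by $[a,b]$. It has a parameter in $\overline\D_{1/10}$ on both discs. We give $\cA\times\cB$ the product measure. On the affine chart we write $\omega=dd^c\rho$, with $0\le\rho\le C_0$ on all the discs.

\subsection{A Bernstein--Walsh inequality}
We say that a function $v$ on $\PP^N$ is \emph{normalized} if $v([a,b])\le0$ on a set of pairs of measure at least $1/2$.

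\begin{lem}\label{l:energy}
There is a constant $C_1>0$ with the following property. For every continuous normalized $\omega$-psh function $v$, there are $\cA'\subset\cA$ and $\cB'\subset\cB$, of measure at least $9/10$, such that $v\le C_1$ on $a(\D_{1/2})$ and $b(\D_{1/2})$ for all $a\in\cA'$, $b\in\cB'$.
\end{lem}

\begin{proof}
We first prove that, for some $C$ and every continuous $\omega$-psh function $v$,
\begin{equation}\label{e:spread}
\nu_\cA\Big\{a:\ \nu_\cB\{b: v([a,b])\le0\}\geq\tfrac1{10}\ \text{ and }\ \sup_{a(\D_{1/2})}v>C\Big\}\le\tfrac1{20}.
\end{equation}
We replace $v$ by a smooth non-negative $\omega$-psh function within distance $1$ of $\max(v,0)$. Let $S$ be a closed current as in Lemma~\ref{l:grid}(2). For $s\geq2$, Stokes' formula gives
$$
\frac1s\int e^{-v/s}\,dv\wedge d^cv\wedge S=\int e^{-v/s}\,dd^cv\wedge S\le\int(\omega+dd^cv)\wedge S=\int\omega\wedge S.
$$
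So the Dirichlet energy of $\min(v\circ a,s)$ on $\D$ has $\nu_\cA$-average $O(s)$.

Suppose that $a$ satisfies the first condition in \eqref{e:spread}, and that $v>s+C_0$ somewhere on $a(\D_{1/2})$. Then $v\circ a\le1$ on a subset of $\overline\D_{1/10}$ of capacity at least $c_0$. By the maximum principle for $(v+\rho)\circ a$, we also have $v\circ a>s$ on a path joining the circles of radii $1/2$ and $3/4$. Both sets carry probability measures of bounded logarithmic energy. The integrals of a function against two such measures differ by at most a constant times the square root of its Dirichlet energy. Thus $\min(v\circ a,s)$ has energy at least $cs^2$. These $a$ therefore have measure $O(1/s)$, which proves \eqref{e:spread}.

Now let $v$ be normalized. The first condition in \eqref{e:spread} holds on a set of measure at least $4/9$. So $v\le C$ on $a(\D_{1/2})$ for a set of $a$ of measure at least $1/10$. The symmetric version of \eqref{e:spread}, applied to $v-C$, gives $\cB'$. Then \eqref{e:spread}, applied to $v-2C$, gives $\cA'$.
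\end{proof}

The sets in Lemma~\ref{l:energy} depend on $v$. The key point is to remove this dependence.

\begin{prop}\label{p:BW}
There are compact sets $\cA_*\subset\cA$, $\cB_*\subset\cB$ of measure at least $9/10$, and a constant $C_2$, such that the following holds. Let $\mathcal G=\{[a,b]:a\in\cA_*,\ b\in\cB_*\}$. Every polynomial $Q$ of degree at most $\delta$ on the affine chart satisfies
$$
|Q|\le e^{C_2\delta}\max_{\mathcal G}|Q|\qquad\text{on }a(\D_{1/2})\cup b(\D_{1/2}),\quad\text{for all }a\in\cA_*,\ b\in\cB_*.
$$
\end{prop}

\begin{proof}
Enumerate as $v_1,v_2,\dots$ the normalized functions of the form $\delta^{-1}\log|Q|-\rho$, where $\deg Q\le\delta$ and $Q$ has coefficients in $\mathbb Q(i)$. The function $U_k=\max(0,v_1,\dots,v_k)$ is continuous and $\omega$-psh. Let $s_k\geq0$ be the least number such that $U_k-s_k$ is normalized. We claim that $(s_k)$ is bounded.

Apply Lemma~\ref{l:energy} to $U_k-s_k$. On the half-discs of the resulting sets $\cA',\cB'$, all the $v_j$ with $j\le k$ are at most $M:=s_k+C_1$. Fix such a $j$. Since $v_j$ is normalized, the set
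$$
\cA''=\big\{a\in\cA':\ \nu_\cB\{b:v_j([a,b])\le0\}\geq1/10\big\}
$$
has measure at least $1/10$. By Lemma~\ref{l:grid}(3) and the two-constants theorem, applied to $(v_j+\rho)\circ a$, we have $v_j\le(1-c)M+C$ on $a(\overline\D_{1/10})$ for $a\in\cA''$. Every disc $b\in\cB'$ meets all of these discs. The two-constants theorem on $b$ then gives $v_j\le(1-c^2)M+C$ on $b(\overline\D_{1/10})$.

The constants are independent of $j$ and $k$, and $\cB'$ is independent of $j$. So the same bound holds for $U_k$ at $[a,b]$ whenever $b\in\cB'$. It follows that $s_k\le(1-c^2)(s_k+C_1)+C$, which proves the claim.

The sets of $a$ such that $U_k\le C_1+\sup_ls_l$ on $a(\D_{1/2})$ are compact, decrease with $k$, and have measure at least $9/10$. Let $\cA_*$ be their intersection, and define $\cB_*$ in the same way. If $Q$ has coefficients in $\mathbb Q(i)$ and $|Q|\le1$ on $\mathcal G$, then $\delta^{-1}\log|Q|-\rho$ is normalized. This gives $|Q|\le e^{C_2\delta}$ on the half-discs. The general case follows by density and homogeneity.
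\end{proof}

\subsection{The dimension count}

\begin{proof}[Proof of Theorem~\ref{t:equal}]
Given $L\geq2$, choose $a_1,\dots,a_L\in\cA_*$ such that the $h_{a_l}(0)$ are Fekete points of $\{h_a(0):a\in\cA_*\}$. Then $\prod_{j\ne l}|h_{a_l}(0)-h_{a_j}(0)|\geq c_0^{L-1}$ for each $l$. The graphs are limits of disjoint graphs, so $h_{a_l}-h_{a_j}$ does not vanish. Harnack's inequality gives
$$
|h_{a_l}(x)-h_{a_j}(x)|\geq|h_{a_l}(0)-h_{a_j}(0)|^2\qquad\text{for }|x|\le1/10 .
$$
For $b\in\cB_*$, let $(x_l,y_l)$ be the projection of $[a_l,b]$. The bounds on the slopes give $|y_l-y_j|\geq\frac12|h_{a_l}(x_l)-h_{a_j}(x_l)|$. Hence
\begin{equation}\label{e:nodes}
\prod_{j\ne l}|y_l-y_j|\geq e^{-C_3L},
\end{equation}
with $C_3$ independent of $b$, $l$ and $L$.

Fix an integer $K$ such that $Le^{C_3L}5^{-KL}\le2^{-L}$ for all $L$. Let $Q$ be a polynomial of degree at most $\delta$ such that each $Q\circ a_l$ vanishes to order $KL$ at $0$. Set $M=e^{C_2\delta}\max_{\mathcal G}|Q|$. By Proposition~\ref{p:BW} and the Schwarz lemma, $|Q([a_l,b])|\le5^{-KL}M$. We interpolate $Q\circ b$ at the points $y_l$. By \eqref{e:nodes}, the Lagrange polynomial is at most $2^{-L}M$ on $\overline\D_{1/10}$. By Hermite's formula on the circle of radius $1/2$, the remainder there is at most $2^{1-L}M$. Thus
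$$
\max_{\mathcal G}|Q|\le3\cdot2^{-L}e^{C_2\delta}\max_{\mathcal G}|Q| .
$$
For a suitable $L=O(\delta)$, this forces $Q$ to vanish on $\mathcal G$. We imposed $KL^2=O(\delta^2)$ linear conditions. So the Hilbert function of the Zariski closure $Z$ of $\mathcal G$ is $O(\delta^2)$, and $\dim Z\le2$.

By Lemma~\ref{l:grid}(3) and the identity theorem, $Z$ contains every disc $a\in\cA_*$. Now take one of the graphs in $W^s(p)$ used to define $\cB$. By Lemma~\ref{l:grid}(1) and (3), its lift meets these discs at infinitely many points of a compact set. Hence $Z$ contains the lift of $W^s(p)$. It then contains $W(q)$ for all $q\in\cH$, and therefore the lift of $W^u(p)$.
\end{proof}

\section{From an inclusion to an algebraic subbundle}\label{s:incl}

In this section, we remove the assumption that the two subbundles have the same rank.

\begin{thm}\label{t:sandwich}
Let $V$ be a $u$-bundle and $V'$ an $s$-bundle in an equivariant bundle $\cE$, with $V(q)\subset V'(q)$ for all $q\in\cH$. Then there is an algebraic $u$-bundle $W\supset V$ such that $W(q)\subset V'(q)$ for all $q\in\cH$.
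\end{thm}

From now on, $(x,y)$ are coordinates near $p$, defined on a neighborhood of the closed unit bidisc, in which
\begin{equation}\label{e:normal}
f(x,y)=\big(\lambda x(1+xy\,g_1(x,y)),\ \kappa y(1+xy\,g_2(x,y))\big)
\end{equation}
with $g_1,g_2$ small. This standard normal form requires no non-resonance condition; see \cite{DF17,CD24}. We normalize $\psi^u(x)=(x,0)$ and $\psi^s(y)=(0,y)$. We denote by $\cH^u$ and $\cH^s$ the sets of points of $\cH$ in the unit discs of the $x$-axis and of the $y$-axis.

\subsection{Tame sequences}
A sequence $(\varphi_n)$ in $H^\infty(\D)$, possibly vector-valued, is \emph{tame} if its norm grows at most exponentially and, for every $\varepsilon>0$, it is within $O(\varepsilon^n)$ of a fixed finite-dimensional subspace. Sums and products of tame sequences are tame. If $(\varphi_n)$ is tame and $\|\varphi_n\|\geq c^n$ along a subsequence, then $\varphi_n/\|\varphi_n\|$ is relatively compact in norm along this subsequence.

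Trivialize an equivariant bundle near $p$. Let $\Delta$ be a germ of curve transverse to the $y$-axis at $(0,\eta)$, with $0<|\eta|<1$, and let $w$ be a holomorphic section of the bundle over $\Delta$. For large $n$, the piece of $f^n(\Delta)$ through $(0,\kappa^n\eta)$ is a graph $y=h_n(x)$ over $\D$. Let $w_n(x)$ be the image of $w$ on it.

\begin{lem}\label{l:tame}
The sequences $(h_n)$ and $(w_n)$ are tame, and $h_n=\kappa^n\eta\,(1+o(1))$ uniformly on $\D$.
\end{lem}

\begin{proof}
The last statement follows from \eqref{e:normal}, since $\sum_l|x_ly_l|\to0$ along orbit segments $(x_l,y_l)_{0\le l\le n}$ in the bidisc.

We have $h_{n+1}=\Psi(h_n)$ and $w_{n+1}=M(h_n)w_n$. Here $\Psi$ is the graph transform, which is holomorphic near its fixed point $0\in H^\infty(\D)$, and $M$ is a holomorphic operator-valued map. The operators $D\Psi(0)$ and $M(0)$ are compact, as they factor through restriction to a smaller disc.

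Call a finite sum of terms $n^j\tau^nv$, with $\tau\in\C^*$ and $v\in H^\infty(\D)$, a quasi-polynomial. Suppose that $L$ is a compact operator and that $v_{n+1}-Lv_n$ is a quasi-polynomial up to $O(\varepsilon^n)$. Then $v_n$ is a quasi-polynomial up to $O(\varepsilon_1^n)$, for any $\varepsilon_1>\varepsilon$. Indeed, we may subtract a quasi-polynomial particular solution, which exists by the Riesz theory. We then split $L$ into a finite-dimensional part and a part of spectral radius less than $\varepsilon$.

Now suppose that $h_n$ is a quasi-polynomial up to $O(\varepsilon^n)$. Since $h_n=O(|\kappa|^n)$, Taylor's formula shows that $\Psi(h_n)-D\Psi(0)h_n$ is one up to $O(|\varepsilon\kappa|^n)$. So the error can be improved by a fixed exponential factor. By induction, $h_n$ has such an expansion for every $\varepsilon>0$. The same induction applies to $w_{n+1}=M(0)w_n+(M(h_n)-M(0))w_n$, starting from $w_n=O(C^n)$. A quasi-polynomial takes its values in a finite-dimensional space, so the lemma follows.
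\end{proof}

\subsection{Divided differences}

\begin{proof}[Proof of Theorem~\ref{t:sandwich}]
Consider the germs at $p$ of holomorphic subbundles along the $x$-axis which are contained in $V'$ at all points of $\cH^u$ close to $p$. This class is stable under sums, so it has a largest element $W$. This germ is invariant and contains $V$. It extends to a $u$-bundle, and $W(q)\subset V'(q)$ for all $q\in\cH$. By Theorem~\ref{t:equal}, it suffices to find an $s$-bundle equal to $W$ on $\cH$. We trivialize $\cE$ near $p$ so that $W=\C^r\times\{0\}$ on the $x$-axis. Since $\cH$ is countable, a diagonal argument allows us to take all the limits in Steps 1 and 2 along a single subsequence.

\smallskip
\emph{Step 1: convergence.} For $q\in\cH^s$, apply Lemma~\ref{l:tame} to the germ of $W^u(p)$ at $q$ and to a non-vanishing Pl\"ucker vector of $W$ on it. We obtain graphs $y=h_{q,n}(x)$ contained in $W^u(p)$, and tame Pl\"ucker vectors $w_{q,n}$ of $W$ over them, with $\|w_{q,n}\|\geq c^n$. The limit of $w_{q,n}/\|w_{q,n}\|$ defines a subbundle $W_\infty$ of rank $r$ along the $x$-axis.

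If $q'\in\cH^u$, these graphs cut the germ of $W^s(p)$ at $q'$ in transverse homoclinic points which tend to $q'$. So $W_\infty(q')\subset V'(q')$, except possibly at the zeros of the limit vector. By maximality, $W_\infty=W$. Hence, over $y=h_{q,n}(x)$, the bundle $W$ is the graph of a meromorphic matrix $Z_{q,n}(x)$, which tends to $0$ locally uniformly outside a discrete subset of $\D$. Up to sign, its entries are coordinates of $w_{q,n}$ divided by the first one.

\smallskip
\emph{Step 2: boundedness of divided differences.} For distinct $q_0,\dots,q_N\in\cH^s$, set
$$
D_n[q_0,\dots,q_N]=\sum_{j=0}^N\frac{Z_{q_j,n}}{\prod_{l\ne j}(h_{q_j,n}-h_{q_l,n})}.
$$
This is a tame sequence divided by a sequence of functions. The latter, once divided by constants of modulus at least $c^n$, converges to a non-zero function. So there are two possibilities outside a discrete subset of $\D$. Either $D_n$ is locally bounded, or there are $R_n\to\infty$ such that $D_n/R_n$ converges locally uniformly to a non-zero matrix $D$, meromorphic on $\D$.

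We show by induction on $N$ that the first one always holds. The case $N=0$ is Step~1. For $N\geq1$, let $P_n(x,y)$ be the polynomial in $y$ of degree less than $N$ such that $P_n(x,h_{q_j,n}(x))=Z_{q_j,n}(x)$ for $j<N$. By Newton's formula and the induction hypothesis, its coefficients are locally bounded outside a discrete set, and
\begin{equation}\label{e:newton}
Z_{q_N,n}(x)-P_n(x,h_{q_N,n}(x))=D_n[q_0,\dots,q_N](x)\prod_{j<N}\big(h_{q_N,n}(x)-h_{q_j,n}(x)\big).
\end{equation}
By Lemma~\ref{l:tame}, the product has modulus comparable to $|\kappa|^{nN}$.

Take $q'=(x',0)\in\cH^u$ outside these discrete sets, and write the germ of $W^s(p)$ at $q'$ as $x=k(y)$. It meets the graph of $h_{q_j,n}$ at a point with $y$-coordinate $y_{j,n}=O(|\kappa|^n)$. Let $G(y)$ be any holomorphic linear form on $\cE$ along this germ which vanishes on $V'$. The functions
$$
\phi_n(y)=G(y)\begin{pmatrix}I\\ P_n(k(y),y)\end{pmatrix}
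$$
are holomorphic and uniformly bounded on a fixed neighborhood of $0$. Since $W\subset V'$ on $\cH$, they vanish at the $N$ distinct points $y_{j,n}$, $j<N$. Therefore $\phi_n(y_{N,n})=O(|\kappa|^{nN})$. The inclusion $W\subset V'$ also holds at the last intersection point. Together with \eqref{e:newton}, it gives
$$
G(y_{N,n})\begin{pmatrix}0\\ D_n(k(y_{N,n}))\end{pmatrix}=O(1).
$$
If the second possibility held, we could divide by $R_n$ and obtain $\{0\}\times\operatorname{Im}D(x')\subset V'(q')$. This would hold for all $q'\in\cH^u$ close to $p$, contradicting the maximality of $W$.

\smallskip
\emph{Step 3: the $s$-bundle.} Let $C_4$ be a Lipschitz constant for the action of $f^{-1}$ on the Grassmannian bundle. Fix $N$ with $C_4|\kappa|^N<1$, and distinct points $q_0,\dots,q_{N-1}\in\cH^s$. Choose $x'\in\D\setminus\{0\}$ outside the countably many discrete sets of Step~2. Let $W_n$ be the graph of $P_n(x',\cdot)$, viewed as a subbundle over the line $\{x=x'\}$. By \eqref{e:newton}, for every $q\in\cH^s$, the distance between $W_n$ and $W$ at $(x',h_{q,n}(x'))$ is $O(|\kappa|^{nN})$.

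Now apply $f^{-n}$. The preimage of the line contains a graph over the $y$-axis which converges to this axis. The points $f^{-n}(x',h_{q,n}(x'))$ lie on this graph, and tend to $q$ along $W^u(p)$. By the choice of $N$, the values of $f^{-n}(W_n)$ at these points tend to $W(q)$.

The Pl\"ucker vector of $W_n$ is a polynomial in $y$ of bounded degree, with bounded coefficients and first coordinate $1$. Apply Lemma~\ref{l:tame} for $f^{-1}$ to each of its monomials. We see that its image under $f^{-n}$ is tame, and its norm is at least $c^n$. A normalized limit defines a holomorphic subbundle $W'$ along the $y$-axis, with $W'(q)=W(q)$ for all $q\in\cH^s$ outside a discrete subset of $\D$. As $\cH^s$ accumulates at $p$, the identity theorem shows that $W'$ is invariant. It extends to an $s$-bundle, and by invariance $W'=W$ on all of $\cH$.
\end{proof}

\section{Unstable multipliers near homoclinic orbits}\label{s:homoclinic}

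We now consider the family $(X_t,f_t)$. The point $p$ and each point of $\cH$ move holomorphically for small $t$. A dot denotes the derivative at $t=0$. All conditions on $\lambda\kappa$ refer to $t=0$.

\subsection{The homoclinic expansion}
The coordinates \eqref{e:normal} can be chosen holomorphic in $t$. Replacing $x$ by $x+x^2y\,\varphi(y)$ adds $\lambda\kappa\varphi(\kappa y)-\varphi(y)$ to $g_1(0,y)$. Replacing $x$ by $x+x^2y\,\varphi(x)$ adds $\lambda\kappa\varphi(\lambda x)-\varphi(x)$ to $g_1(x,0)$. Solving for the Taylor coefficients of $\varphi$, we may assume that, for a holomorphic function $\gamma=\gamma(t)$,
\begin{equation}\label{e:normal2}
g_1(0,y)\equiv\gamma\ \text{ if }|\lambda\kappa|\le1,\qquad g_1(x,0)\equiv\gamma\ \text{ if }|\lambda\kappa|\geq1,\qquad\gamma\equiv0\ \text{ if }\lambda\kappa\ne1.
\end{equation}
In each case, the divisors $1-\lambda\kappa^j$ or $1-\lambda^j\kappa$ that occur are bounded away from $0$.

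Let $\theta$ be the section of $T^*$ along $W^s(p)$ which equals $dx$ on the $y$-axis and satisfies $f^*\theta=\lambda\theta$. Its kernel is the stable direction. For $q=\psi^u(\zeta)\in\cH$, set
$$
m(q):=\theta\big((\psi^u)'(\zeta)\big)\in\C^*.
$$
We have $m\circ f=m$. For $q=(0,\eta(q))\in\cH^s$, parametrize the germ of $W^u(p)$ at $q$ by $x$. For $q'=(\zeta(q'),0)\in\cH^u$, parametrize the germ of $W^s(p)$ at $q'$ by $y$. Along these germs, define
$$
A(q):=\frac{d}{dx}\Big|_{x=0}\log dx\big((\psi^u)'\big),\qquad B(q'):=\frac{d}{dy}\Big|_{y=0}\log\theta(\partial_x).
$$
For large $n$, the graph of $h_{q,n}$ meets the second germ at a point $q_n\in\cH$.

\begin{lem}\label{l:expansion}
Let $\sigma_0=\max(|\lambda|^{-1},|\kappa|)$ at $t=0$. There is $\sigma_1<\sigma_0$ such that, for $q\in\cH^s$ and $q'\in\cH^u$, and uniformly for small $t$,
\begin{equation}\label{e:expansion}
\log\frac{m(q_n)}{m(q)m(q')}=A\zeta\,\lambda^{-n}+B\eta\,\kappa^n+2\gamma\zeta\eta\sum_{l=0}^{n-1}\lambda^{l-n}\kappa^l+O(\sigma_1^n).
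\end{equation}
Here $A,\eta$ are evaluated at $q$, and $B,\zeta$ at $q'$.
\end{lem}

\begin{proof}
Let $\sigma=\max(|\lambda|^{-1},|\kappa|)$ at the parameter $t$. Let $(x_l,y_l)$, $0\le l\le n$, be the orbit segment ending at $q_n$. By \eqref{e:normal},
$$
x_l=\lambda^{l-n}\zeta\,(1+O(n\sigma^n)),\qquad y_l=\kappa^l\eta\,(1+O(n\sigma^n)).
$$
With $g=2g_1+x\,\partial_xg_1$, we have
$$
Df=\begin{pmatrix}\lambda(1+xy\,g)&O(x^2)\\O(y^2)&\kappa(1+O(xy))\end{pmatrix}.
$$
Hence the slope of $W^u(p)$ at $(x_l,y_l)$ is $O((l+1)\sigma^{2l})$. The $l$-th step thus multiplies the $x$-component of its tangent vector by $\lambda(1+x_ly_l\,g(x_l,y_l)+O(n\sigma^{2n}))$. Now $m(q_n)$ is the value of $\lambda^{-n}\theta\circ Df^n$ on the vector $(\psi^u)'$ at $(x_0,y_0)$. So the left side of \eqref{e:expansion} equals
$$
A\,x_0+B\,y_n+\sum_{l=0}^{n-1}x_ly_l\,g(x_l,y_l)+O(n^2\sigma^{2n}).
$$
By \eqref{e:normal2}, the difference $g-2\gamma$ is $O(x)$ if $|\lambda\kappa|<1$, is $O(y)$ if $|\lambda\kappa|>1$, and is $O(xy)$ if $|\lambda\kappa|=1$. Its contribution to the sum is, respectively,
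$$
O\big(n\max(|\lambda|^{-2},|\kappa|)^n\big),\qquad O\big(n\max(|\lambda|^{-1},|\kappa|^2)^n\big),\qquad O(n\sigma^{2n}).
$$
In each case this is $O(\sigma_1^n)$ for small $t$ and some $\sigma_1<\sigma_0$.
\end{proof}

\begin{lem}\label{l:stationary}
Under condition (1) of Theorem~\ref{t:main}, we have $\dot\lambda=0$ and $\dot m(q)=0$ for all $q\in\cH$.
\end{lem}

\begin{proof}
The first equality is condition (1) at $p$. For the second, we may assume that $q\in\cH^s$ and $f^{-l}(q)\in\cH^u$ for some $l$. For large $n$, there is a saddle point $z_n$ of period $n+l$ close to $q$, which spends $n$ steps in the bidisc and then follows the orbit of $f^{-l}(q)$. It persists over a disc of parameters independent of $n$. Its unstable direction at $f^n(z_n)$ tends to the direction of $\partial_x$. The $x$-component of $Df^l(\partial_x)$ at $q$ is $\lambda^lm(q)$. By the estimates in the previous proof, the next $n$ steps multiply this component by $\lambda^n(1+o(1))$. Hence
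$$
\lambda^{-n-l}\lambda^u(z_n)\longrightarrow m(q)
$$
uniformly in $t$. The orbit of $z_n$ comes close to $p$, so it avoids the periodic curves. The left side therefore has zero derivative at $t=0$, and so does the limit.
\end{proof}

\subsection{Non-vanishing of the leading coefficients}
In this subsection, $t=0$. Let $J^1T$ be the bundle of $1$-jets of vector fields, and set $\cJ=J^1T/\C\cdot\mathrm{Id}$, so that
\begin{equation}\label{e:J}
0\to\cS\to\cJ\to T\to0 .
\end{equation}
A torsion-free connection splits this sequence, by sending a vector to the parallel $1$-jet through it. Every splitting arises from a unique such connection. Indeed, both affine bundles have rank $6$, and a symmetric tensor of the form $\Gamma(w,\xi)=\ell(\xi)w$ is zero.

Along $W^s(p)$, define a linear form $\beta$ on $\cJ$ by
$$
\beta(j^1\xi)=\frac{d}{d\eta}\,\theta(\xi)\big(\psi^s(\eta)\big).
$$
Its kernel is an $s$-bundle. Its restriction to $\cS$ is $M\mapsto\theta(M(\psi^s)')$, which is nowhere zero. At the points of $\cH^u$, we have
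\begin{equation}\label{e:beta}
\beta(j^1\partial_x)=m\,B\,dy\big((\psi^s)'\big).
\end{equation}
If $g_1(x,0)\equiv0$, then $f_*\partial_x=\lambda\partial_x+O(y^2)$, so $j^1\partial_x$ spans a $u$-bundle in $\cJ$.

\begin{prop}\label{p:nonlinear}
Assume that $f$ is not a Kummer example.
\begin{enumerate}
\item If $|\lambda\kappa|\le1$ and $\gamma(0)=0$, then $A\not\equiv0$ on $\cH^s$. If moreover $\lambda\kappa=1$, then $A$ is not a constant multiple of $\eta$.
\item If $|\lambda\kappa|>1$, then $B\not\equiv0$ on $\cH^u$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $A=k\eta$, with $k=0$ unless $\lambda\kappa=1$. Let $\cE$ be the bundle of differential operators of order at most $2$ without constant term:
$$
0\to T\to\cE\to S^2T\to0 .
$$
The operator $\varphi\mapsto(\varphi\circ\psi^u)''$ spans a $u$-bundle $V$. By \eqref{e:normal2}, the function $\tilde x=x-kx^2y/2$ satisfies $\tilde x\circ f=\lambda\tilde x+O(x^3)$. So the operators that annihilate $\tilde x$ form an $s$-bundle $V'$. On $\cH^s$ we have $(\tilde x\circ\psi^u)''=m^2(A-k\eta)=0$. Hence $V\subset V'$ on $\cH$.

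Let $W$ be given by Theorem~\ref{t:sandwich}. It does not contain $T$, because $V'$ does not, and its image in $S^2T$ is non-zero. By Lemma~\ref{l:irred}, it maps isomorphically onto $S^2T$. Such a splitting is a torsion-free connection, contradicting Lemma~\ref{l:connection}.

(2) Suppose that $B\equiv0$. By \eqref{e:beta}, Theorem~\ref{t:sandwich} applies to the line spanned by $j^1\partial_x$ and to $\ker\beta$. The resulting bundle does not contain $\cS$ and has non-zero image in $T$. By Lemma~\ref{l:irred}, it splits \eqref{e:J}. This again contradicts Lemma~\ref{l:connection}.
\end{proof}

\section{An invariant vector field and proof of Theorem~\ref{t:main}}\label{s:proof}

It remains to pass from the motion of the homoclinic points to a global lift of $\partial_t$.

\begin{prop}\label{p:lift}
Assume that $f$ is not a Kummer example, that $\dot\lambda=0$, and that
\begin{equation}\label{e:motion}
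\dot\zeta=k_1\zeta+k_2B\qquad\text{on }\cH^u
\end{equation}
for two constants $k_1,k_2$, where $k_2=0$ unless $\lambda\kappa=1$ and $\gamma(0)=0$. Then the family is birationally trivial to first order.
\end{prop}

\begin{proof}
Define a section of $E$ along $W^u(p)$ by
$$
\alpha(\zeta)=\frac{d}{dt}\Big|_{t=0}\psi^u_t(e^{k_1t}\zeta).
$$
It lifts $\partial_t$, and it is invariant because $\dot\lambda=0$. The tangent planes to $\bigcup_tW^s(p_t)$ form an $s$-bundle in $E$. It is the kernel of a linear form $\hat\theta$ which extends $\theta$. The velocity of a point of $\cH^u$ lies in this plane, and by \eqref{e:motion} it equals $\alpha+k_2B\,\partial_x$. Thus
\begin{equation}\label{e:relation}
\hat\theta(\alpha)+k_2\,mB=0\qquad\text{on }\cH^u.
\end{equation}

Suppose that $k_2=0$. Theorem~\ref{t:sandwich} gives an algebraic $u$-bundle $W\subset E$ which contains $\alpha$ and does not contain $T$. By Lemma~\ref{l:irred}, we have $W\cap T=0$. So $\alpha$ is algebraic, and its barycenter is the required invariant meromorphic lift of $\partial_t$.

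We now show that $k_2\ne0$ is impossible. The bundle $\mathcal K=(E\otimes T^*)/\C\cdot\mathrm{Id}$ is an extension of $T^*$ by $\cS$. Identifying the two copies of $\cS$ in $\mathcal K\oplus\cJ$, we obtain an equivariant extension
$$
0\to\cS\to\cE\to T^*\oplus T\to0 .
$$
The forms $\hat\theta\otimes(\psi^s)'$ on $\mathcal K$ and $\beta$ on $\cJ$ agree on $\cS$. They define a form on $\cE$, whose kernel is an $s$-bundle $V'$ not containing $\cS$. Since $\lambda\kappa=1$ and $g_1(x,0)\equiv0$ at $t=0$, both $\alpha\otimes dy$ and $j^1\partial_x$ are multiplied by $\lambda$ under $f_*$. So $\alpha\otimes dy+k_2\,j^1\partial_x$ spans a $u$-bundle $V$. By \eqref{e:beta} and \eqref{e:relation}, we have $V\subset V'$ on $\cH$.

Let $W$ be given by Theorem~\ref{t:sandwich}. By Lemma~\ref{l:irred}, it maps isomorphically onto a subbundle $\overline W\subset T^*\oplus T$ which projects onto both factors. If $\overline W$ contains $0\oplus T$, then $W$ splits \eqref{e:J}, contradicting Lemma~\ref{l:connection}. Otherwise, $\overline W$ is the graph of an invariant algebraic isomorphism $T^*\to T$. Its symmetric part vanishes by Lemma~\ref{l:irred}, so it is given by an invariant algebraic area form $\Omega$.

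The splittings of $\cE$ over $\overline W\simeq T$ form an affine bundle modeled on $\operatorname{Hom}(T,\cS)$. A pair $(\alpha_0,\nabla)$, formed by a lift of $\partial_t$ and a torsion-free connection with $\nabla\Omega=0$, determines such a splitting. This defines an equivariant affine map with linear part
$$
T\oplus S^3T\longrightarrow\operatorname{Hom}(T,\cS).
$$
The linear part commutes with $\mathrm{SL}(T)$ and is non-zero on each of the two non-isomorphic irreducible summands. Both sides have rank $6$, so it is an isomorphism. Thus $W$ corresponds to a unique pair $(\alpha_0,\nabla)$, which is invariant and algebraic. This contradicts Lemma~\ref{l:connection}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume (2). Near a cycle outside the periodic curves, the invariant lift is holomorphic. In local trivializations of $\cX$ tangent to it, we have $f_t=f+O(t^2)$. This gives (1).

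Assume (1), and set $\tau=\dot\kappa/\kappa$. The error term in \eqref{e:expansion} is holomorphic in $t$, so we may differentiate it by Cauchy's estimate. By Lemma~\ref{l:stationary}, for all $q\in\cH^s$ and $q'\in\cH^u$,
$$
(A\zeta)^{\boldsymbol\cdot}\,\lambda^{-n}+\big((B\eta)^{\boldsymbol\cdot}+n\tau B\eta\big)\kappa^n+\big(2n(\gamma\zeta\eta)^{\boldsymbol\cdot}+n(n-1)\tau\gamma\zeta\eta\big)\lambda^{-n}=O(\sigma_1^n).
$$
The third term is present only if $\lambda\kappa=1$. After grouping like terms, the coefficient of each $n^jz^n$ with $|z|=\sigma_0$ must vanish. There are four cases.

\smallskip
\emph{Case 1: $|\lambda\kappa|\le1$ and $\lambda\kappa\ne1$.} Then $(A\zeta)^{\boldsymbol\cdot}=0$. By Proposition~\ref{p:nonlinear}, we can choose $q$ with $A(q)\ne0$. This gives \eqref{e:motion} with $k_2=0$.

\emph{Case 2: $\lambda\kappa=1$ and $\gamma(0)\ne0$.} The coefficient of $n^2$ gives $\tau=0$. The coefficient of $n$ then gives $(\gamma\zeta\eta)^{\boldsymbol\cdot}=0$. Again \eqref{e:motion} holds with $k_2=0$.

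\emph{Case 3: $\lambda\kappa=1$ and $\gamma(0)=0$.} The constant coefficient gives
$$
A\dot\zeta+\dot A\zeta+\eta\dot B+\dot\eta B=0 .
$$
By Proposition~\ref{p:nonlinear}, the functions $A$ and $\eta$ are linearly independent on $\cH^s$. A linear combination of these identities for two points $q$ therefore eliminates $\dot B$ and has coefficient $1$ in front of $\dot\zeta$. This is \eqref{e:motion}.

\emph{Case 4: $|\lambda\kappa|>1$.} Then $\tau B\eta=0$ and $(B\eta)^{\boldsymbol\cdot}=0$. By Proposition~\ref{p:nonlinear}, we can choose $q'$ with $B(q')\ne0$. We get $\dot\kappa=0$ and $\dot\eta=k_1\eta$ on $\cH^s$. These are the assumptions of Proposition~\ref{p:lift} for $f^{-1}$, with $k_2=0$. Our choice of $p$ is symmetric under $f\mapsto f^{-1}$.

\smallskip
In all cases, Proposition~\ref{p:lift} gives (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:families}]
In a stable algebraic family, the continuation of a saddle point is parametrized by a finite cover of $\Lambda$. On this quasi-projective curve, $1/\lambda^u$ is bounded and holomorphic, hence constant. So it is enough to treat the first assumption.

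Suppose that uncountably many $f_t$ are not Kummer examples. For each of them, Theorem~\ref{t:main} gives an invariant meromorphic line field in $T\cX|_{X_t}$, generically transverse to $X_t$. It is unique, since two invariant lifts of $\partial_t$ differ by an invariant rational vector field, which vanishes by Lemma~\ref{l:irred}. Uncountably many of the graphs of these line fields in $\PP(T\cX)$ have the same Hilbert polynomial. The corresponding relative Hilbert space is proper over $\Lambda$, and the graphs of invariant, generically transverse line fields form a constructible subset of it. This subset has exactly one point over uncountably many $t$, hence over all $t$ outside a discrete set $\Sigma$. Enlarging $\Sigma$ if necessary, we obtain, locally over $\Lambda\setminus\Sigma$, an $F$-invariant meromorphic vector field which lifts $\partial_t$ and whose polar set contains no fiber.

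Fix $t\notin\Sigma$. The polar set meets $X_t$ in periodic curves. Contract them, and let $U\subset X_t$ be the preimage of a small Stein neighborhood of the resulting points. For $s$ close to $t$, the flow maps $X_t\setminus U$ into $X_s$. By the Hartogs--Levi extension theorem, this map extends to a rational map $X_t\dashrightarrow X_s$. The reverse flow gives its inverse, and it conjugates $f_t$ to $f_s$. We conclude because $\Lambda\setminus\Sigma$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:metric}]
The proof of Theorem~\ref{t:main} uses condition (1) only at saddle points homoclinically related to $p$. So the birationally trivial directions form the common kernel of the differentials of their unstable multipliers. Since $T_0\Lambda$ is finite-dimensional, finitely many of these saddle points suffice. They lie, together with the fixed point $p$, in a mixing, locally maximal hyperbolic set, all of whose periodic points are homoclinically related to $p$.

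By the argument of \cite[Section 3]{BH26} and Liv\v{s}ic's theorem, a vector is null for the associated form exactly when the unstable multipliers of all periodic points of this set are stationary in its direction. This proves the first statement. Under the additional assumptions, an invariant lift is holomorphic, so it forces the Kodaira--Spencer class to vanish. The kernel is then zero. We conclude by the continuity of the form and the inverse function theorem.
\end{proof}

\end{document}
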